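\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\bDiff}{\widetilde{\mathrm{Diff}}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Sym}{\mathrm{Sym}}
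\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Mfld}{\mathrm{Mfld}}

\title{Tautological rings of simply-connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed simply-connected manifold of even dimension at least six. We show that the relations among generalised Miller--Morita--Mumford classes of $M$-bundles over simply-connected bases are exactly those which hold for families of homotopy Frobenius algebras satisfying the signature formula. For K\"ahler manifolds and for homogeneous spaces of positive Euler characteristic this describes the ring of these classes explicitly, nilpotent elements included. We also show that the tautological ring of $S^n\times S^n$ is not finitely generated for odd $n\geq 9$.
\end{abstract}

\maketitle

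\section{Introduction}

Let $M$ be a closed oriented smooth manifold of dimension $d=2n$, and write
\[P=H^*(BSO(d);\QQ)=\QQ[p_1,\ldots,p_{n-1},e].\]
Evaluating $c\in P$ on the vertical tangent bundle of the universal $M$-bundle and integrating along the fibres gives a class $\kappa_c\in H^{|c|-d}(B\Diff^+(M);\QQ)$. These classes generate the \emph{tautological ring} $R^*(M)$. We write $R_0^*(M)$ for its image in the cohomology of $B\Diff_0(M)$, where $\Diff_0(M)$ is the identity component. If $M$ is simply-connected and $d\geq 6$, then the kernel of $R^*(M)\to R^*_0(M)$ consists of nilpotent elements \cite[Proposition 5.2]{GGRW}.

Galatius, Grigoriev and Randal-Williams \cite{GGRW} calculated $R^*(M)$ modulo nilpotents for $W_g=\#^gS^n\times S^n$ with $n$ odd. Their relations have two sources: the cohomology of the fibre is a finite-dimensional algebra with Poincar\'e duality, and the Hirzebruch classes $\cL_i$ obey the family signature theorem. Our goal is to show that, for every simply-connected $M$ of even dimension at least six, these two sources account for all relations in $R_0^*(M)$.

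We begin with the case in which the answer is elementary to state. Put $H=H^*(M;\QQ)$, and let $R$ be a non-negatively graded commutative algebra with $R^0=\QQ$ and $R^1=0$. A \emph{family} over $R$ is a graded commutative $R$-algebra structure on $A=R\otimes H$ with unit $1$, together with elements $p_1,\ldots,p_{n-1}\in A$, which reduce modulo $R^{>0}$ to the cup product and the Pontrjagin classes of $M$. Evaluation on $[M]$ gives a trace $\tau:A\to R$, and the form $\tau(ab)$ is non-degenerate. Let $\Delta\in A\otimes_RA$ be the inverse form, let $e\in A$ be its image under multiplication, and set $\kappa_c=\tau(c(p_1,\ldots,p_{n-1},e))$. There is a universal family satisfying
\begin{equation}\label{eq:sig}
\kappa_{\cL_i}=0\quad\text{for all } 4i>d.
\end{equation}
Its base ring $\cU(M)$ is generated by the finitely many structure constants of $A$ and coefficients of the $p_i$ which have degree at least $2$, subject to commutativity, associativity and \eqref{eq:sig}.

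\begin{theorem}\label{thm:explicit}
Let $M$ be a closed simply-connected formal manifold of dimension $2n\geq 6$.
\begin{enumerate}[(i)]
\item The assignment $\kappa_c\mapsto\kappa_c$ defines a ring homomorphism $R^*_0(M)\to\cU(M)$.
\item If $H$ has no non-zero derivations of negative degree, then this homomorphism is injective.
\item If in addition $H$ is concentrated in even degrees and $\Diff^+(M)$ acts on it through a finite group, then $R^*(M)=R^*_0(M)$.
\end{enumerate}
\end{theorem}

Part (ii) applies to all simply-connected compact K\"ahler manifolds \cite{DGMS,Meier} and to all quotients of compact connected Lie groups by connected subgroups of maximal rank \cite{ST}, in dimensions at least six. Here is an instance of (iii).

\begin{corollary}\label{cor:CP}
Let $n\geq3$. Take variables $a_j$ of degree $2j$ and $b_{ij}$ of degree $4i-2j$, and put
\[f=x^{n+1}+\sum_{j=2}^{n+1}a_jx^{n+1-j},\qquad p_i=\binom{n+1}{i}x^{2i}+\sum_{j=0}^{\min(2i-1,n)}b_{ij}x^j\quad(0<i<n).\]
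Let $\kappa_c$ be the coefficient of $x^n$ in the remainder of $c(p_1,\ldots,p_{n-1},f')$ modulo $f$. Then $R^*(\CC P^n)$ is the subring of $\QQ[a_j,b_{ij}]/(\kappa_{\cL_i}\mid 4i>2n)$ generated by the $\kappa_c$.
\end{corollary}

For general $M$ one must allow families whose structure is defined only up to coherent homotopy. We call these \emph{virtual manifolds}, and define them in Section \ref{sec:local}. The cochains of $M$ form a virtual manifold $Z_M$. It is equivalent to the one given by any Poincar\'e duality model of $M$ \cite{LS} together with cocycles representing the Pontrjagin classes (Proposition \ref{prop:unique}).

A \emph{test algebra} is a finite-dimensional non-negatively graded commutative dga $S$ with $S^0=\CC$ and $S^1=0$. Let $\Def^\sigma_M(S)$ be the space of deformations of $Z_M$ over $S$ equipped with nullhomotopies of the $\kappa_{\cL_i}$ for $4i>d$. This space is defined purely algebraically. Our main result is the following, in which $\Map_*$ denotes the space of augmented algebra maps.

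\begin{theorem}\label{thm:main}
Let $M$ be a closed simply-connected manifold of dimension $2n\geq6$. There is an equivalence
\[\Map_*\big(C^*(B\Diff_0(M);\CC),S\big)\overset{\sim}\longrightarrow\Def^\sigma_M(S),\]
natural in the test algebra $S$ and compatible with the classes $\kappa_c$. In particular, a polynomial in the $\kappa_c$ vanishes in $R_0^*(M)$ if and only if it vanishes on every point of every $\Def_M^\sigma(S)$.
\end{theorem}

\begin{corollary}\label{cor:invariance}
For such $M$, the rings $R_0^*(M)$ and $R^*(M)/\sqrt0$ and the complex minimal model of $B\Diff_0(M)$ depend only on the rational homotopy type of $M$, its fundamental class and its rational Pontrjagin classes.
\end{corollary}

The ring $R^*(W_g)$ is finitely generated for $g\neq1$ \cite{Grigoriev,GGRW,RW18}, and the case $g=1$ was left open in \cite[Section 5.4]{GGRW}. As far as we know, the following gives the first tautological rings of even-dimensional manifolds which are not finitely generated.

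\begin{theorem}\label{thm:notfg}
If $n\geq9$ is odd, then $R^*(S^n\times S^n)$ is not finitely generated.
\end{theorem}

We do not determine the kernel of $R^*(M)\to R_0^*(M)$ in general. Its elements are nilpotent, and they depend on the cohomology of the mapping class group.

\subsection{Earlier work}
Upper bounds for tautological rings in terms of the cohomology of the fibre and the signature theorem were developed by Grigoriev \cite{Grigoriev}, Randal-Williams \cite{RW18}, Prigge \cite{Prigge,Prigge2} and Berglund \cite{Berglund}, and part (ii) of Theorem \ref{thm:explicit} follows from part (i) by their kind of argument. Lower bounds have come from Lie group actions \cite{GGRW,RW18} and from large genus \cite{GRW}. Baraglia \cite{Baraglia} obtained complete calculations for some $4$-manifolds by gauge theory. What is new here is that every algebraic family is realised by smooth bundles.

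The strategy of playing embedding calculus against large genus is due to Weiss \cite{Weiss21}. It was developed by Kupers and Randal-Williams \cite{KRWalg,KRWdisc}, and used by Krannich and Kupers \cite{KKPW} to construct topological bundles. Section \ref{sec:compare} is a rational version of arguments of Knudsen--Kupers \cite{KnK} and Krannich--Kupers \cite{KKdisc}. The expectation that graphs govern diffeomorphism groups goes back to Kontsevich \cite{Kon}, and graphical models for configuration spaces and embedding calculus are constructed in \c{}\cite{CW,Idrissi,Willwacher,FNW}. Operations on cochains supported near the diagonal were proposed by Johnson-Freyd \cite{JF}. Theorem \ref{thm:local} is a relative of the equivariant formality of the little discs operad \cite{KW,BCH}, but we prove it directly.

\section{Local operations on cochains}\label{sec:local}

In this section we show that the natural operations on the cochains of oriented $d$-manifolds are those of a Frobenius algebra. Here and in Section \ref{sec:closed} coefficients are complex, and $P$ denotes $P\otimes\CC$.

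\subsection{Virtual manifolds}
An \emph{algebra} is a commutative dga, with quasi-isomorphisms inverted. A \emph{tensor category} is a small stable idempotent-complete $\CC$-linear symmetric monoidal $\infty$-category, and $\Hom$ denotes its mapping complexes. We identify a symmetric monoidal dg category with the tensor category of perfect complexes over it.

Let $\cP$ be the following graded symmetric monoidal category. It has an object $A^I$ for each finite set $I$. A basis of $\Hom(A^I,A^J)$ is given by the partitions of $I\sqcup J$ into blocks which all meet $J$, each block being labelled by a monomial $c\in P$. A block containing $j$ elements of $J$ has degree $|c|+d(j-1)$. To compose two morphisms, form the graph whose vertices are their blocks and whose edges are the elements of the middle set. Each component of this graph gives a block, labelled by $e^{b_1}$ times the product of its labels, where $b_1$ is the first Betti number of the component.

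A \emph{virtual manifold} over an algebra $S$ is a tensor functor $Z:\cP\to\Perf(S)$; we often write $A$ for $Z(A)$. A strict example is given by a commutative dg $S$-algebra $A$, finite and free as a module, with cocycles $p_i$ and a symmetric cocycle $\Delta\in A\otimes_SA$ of degree $d$ satisfying $(a\otimes1)\Delta=(1\otimes a)\Delta$. A block then multiplies its inputs and its label, and comultiplies the result using $\Delta$. In particular the families of the introduction are virtual manifolds.

Let $\Mfld$ be the $\infty$-category of interiors of compact oriented $d$-manifolds and orientation-preserving embeddings. The letter $D$ will denote a finite disjoint union of open discs.

\begin{theorem}\label{thm:local}
There is a fully faithful tensor functor from $\cP$ to the $\infty$-category of presheaves of complexes on $\Mfld$, which sends $A$ to $C^*(-)$. On cohomology it induces the cup product, the Pontrjagin classes and the class of the diagonal. Its image contains the presheaves $F_D=C^*(\Emb(D,-))$.
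\end{theorem}

Evaluation at $M$ gives the virtual manifold $Z_M$. The spaces of maps $A^I\to A$ are discrete, so the coherent multiplication on $Z_M(A)$ is the usual one on $C^*(M)$.

\subsection{Kernels}
By a \emph{properad} we mean a collection of complexes $\mathsf Q(I,J)$, for $J\neq\emptyset$, with compositions along connected directed acyclic graphs. We do not require units. The connected morphisms of $\cP$ form a properad $\mathsf P$. Properads are algebras over a coloured operad, so in characteristic zero the strict and the homotopy coherent notions agree \cite{Hinich}.

For a manifold $X$, let $\Omega_\infty(X)$ be the algebra of forms on $X\times\RR$, modulo those which vanish on a set $\{t>f(x)\}$ with $f$ continuous. This is a sheaf resolving $\CC$. It is flabby: a form defined over an open subset extends by zero after multiplication by a cut-off function $\rho(t-f(x))$, with $f\geq 0$ proper on that subset. Its sections can be pulled back, and can be integrated along the fibres of an oriented submersion when their support is proper over the base.

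Let $E=\RR^m\times M\to\RR^m$, and write $E^I$ for its fibre powers. Let $K_E(I,J)$ be the complex of sections of $\Omega_\infty$ on $E^{I\sqcup J}$ supported on the small diagonal, with degrees lowered by $d|I|$. Kernels are composed along a graph by multiplying them and integrating over the variables of the internal edges. This makes $K_E$ a properad. It acts on the complexes $\Omega_\infty(E^{I})$, by multiplying with a kernel and integrating over its inputs. All supports are proper because there is always an output, and the identities needed are instances of Fubini's theorem. By flabbiness and the Thom isomorphism,
\begin{equation}\label{eq:thom}
K_E(I,J)\simeq C^*(M)[-d(|J|-1)].
\end{equation}

These constructions are strictly natural for smooth families of embeddings and for simplicial operators between the affine simplices $\RR^m$, and the latter induce quasi-isomorphisms. They therefore give a presheaf of properads $K$ on $\Mfld$, acting on the presheaf $C^*(-)$. Its homotopy limit $\mathsf K$ is a single properad which acts on this presheaf. As $C^*(-)$ is right Kan extended from the full subcategory $BSO(d)$ on $\RR^d$, the limit may be taken over $BSO(d)$.

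\subsection{Formality}

\begin{proposition}\label{prop:formal}
There is an equivalence of properads $\mathsf K\simeq\mathsf P$ which induces the Thom isomorphism \eqref{eq:thom} on cohomology.
\end{proposition}

\begin{proof}
Let $T=U(1)^n$ act on $\CC^n=\RR^d$, and let $\mathsf K_T$ be the limit of $K$ over $BT$. We first show that $\mathsf K_T$ is formal.

For a finite set $F$ put $V_F=\RR^F/\RR$, so that a translation-invariant kernel on $\CC^n$ is a form on $V_{I\sqcup J}\otimes\CC^n$. Let $\mathsf S(I,J)$ be the Cartan complex of rapidly decreasing $T$-equivariant forms on this space. We write $u_1,\ldots,u_n$ for the equivariant parameters, and normalise the differential $Q$ so that $Q(dz_i)=u_iz_i$ and $Q(d\bar z_i)=-u_i\bar z_i$. Consider a connected graph with legs $F$, with legs and edges $\tilde F$, and with flags $F_v$ at the vertex $v$. Composition along it is restriction followed by integration along
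\begin{equation}\label{eq:span}
\textstyle\bigoplus_vV_{F_v}\longleftarrow V_{\tilde F}\longrightarrow V_F.
\end{equation}
The left map is injective of codimension $b_1$, and the right map is surjective.

Define $\mathsf S_0$ in the same way using sections of $\Omega_\infty$ supported at the origin, and $\mathsf S_\infty$ using germs at $t=\infty$ of forms which are rapidly decreasing locally uniformly in $t$. There are maps of properads $\mathsf S\to\mathsf S_\infty\leftarrow\mathsf S_0\to\mathsf K_T$. The last is the Chern--Weil map, which is strictly defined once $BT$ is replaced by the category of simplices with a $T$-connection and gauge transformations. These maps are quasi-isomorphisms, since in each case the cohomology is free over $\CC[u_1,\ldots,u_n]$ on the Thom class.

For a smooth family $q$ of inner products on a real vector space $V$ of dimension $k$, we use the following variant of the Mathai--Quillen form \cite{MQ}:
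\[\Theta_q=\prod_{i=1}^n(c_0u_i)^k\exp\big(-u_i^{-1}Q\,q(\bar z_i,dz_i)\big),\qquad z_i\in V\otimes\CC.\]
The constant $c_0$ is chosen so that the total integral is $1$ when $k=1$; then $e=\prod_i c_0u_i$. The exponent equals $-q(\bar z_i,z_i)-u_i^{-1}(dq(\bar z_i,dz_i)+q(d\bar z_i,dz_i))$. Thus $\Theta_q$ is closed and rapidly decreasing, and it is polynomial in the $u_i$ because each $u_i^{-1}$ comes with a $dz_i$. It is multiplicative for orthogonal sums, and its restriction to a subspace $V'$ of codimension $b$ is $e^b\,\Theta_{q|V'}$.

We claim that its integral along a surjection is $\Theta_{q'}$, where $q'$ is the quotient inner product. We may assume $n=1$. Write $z=(w,y)$ with $w$ in the kernel, which has dimension $l$ and inner product $a$. Completing the square gives
\[q(\bar z,dz)=a(\bar v,\eta)+q'(\bar y,dy),\qquad v=w+sy,\quad\eta=dw+s\,dy,\]
for a real matrix $s$ depending on the parameters, and
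\[Q\,a(\bar v,\eta)=d(a\bar v)\cdot\eta+a(\bar v,ds\,dy)+u\,a(\bar v,v).\]
Only the first term involves $dw$ or $d\bar w$. The fibre integral picks out its $l$th power, which contributes a constant times $u^{-l}\det(a)$. The second term is antiholomorphic in $v$, so does not affect the remaining Gaussian integral, which is a constant times $\det(a)^{-1}$. The constants are those of the case $a=1$, $s=0$, and the claim follows.

Inner products on the $V_{F_v}$ induce one on $V_F$ through \eqref{eq:span}, and this operation is associative. Let $\mathsf G(I,J)$ be the complex of smooth singular chains, with coefficients in $\CC[u_1,\ldots,u_n]$, on the space of inner products on $V_{I\sqcup J}$. Compose using this operation and multiplication by $e^{b_1}$. By the above, integrating $\Theta_q$ over chains is a map of properads $\mathsf G\to\mathsf S$. The spaces of inner products are contractible, so both this map and the augmentation $\mathsf G\to H^*(\mathsf G)$ are quasi-isomorphisms. Hence $\mathsf K_T$ is formal.

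The Weyl group $\mathcal W$ of $SO(d)$ acts on $\mathsf K_T$, and we may make the action strict. Then $\mathsf K\simeq\mathsf K_T^{\mathcal W}$, and the cohomology of this properad is $\mathsf P$. Let $\mathsf M\to\mathsf K_T^{\mathcal W}$ be a cofibrant replacement. Multiplication by the degree is a derivation of cohomology. As $\mathsf K_T$ is formal and $\mathsf M$ is cofibrant, it is induced by a chain derivation $\mathsf M\to\mathsf K_T$. Averaging over $\mathcal W$ and lifting, we obtain a derivation $\xi$ of $\mathsf M$ which acts on $H^j$ as multiplication by $j$.

We finish as in Petersen's weight argument \cite{Petersen}. Give the derived $\infty$-category of $\CC[\xi]$ the tensor product over $\CC$, with $\xi$ acting as a derivation. The objects on whose $H^j$ the operator $\xi$ acts by $j$ form a monoidal subcategory. There are no extensions between different eigenvalues, so its mapping spaces are discrete, and cohomology identifies it with the category of graded vector spaces. Therefore $\mathsf M\simeq H^*(\mathsf M)$.
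\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
A properad generates a symmetric monoidal dg category, whose morphisms are disjoint unions of operations and formal identities. This construction preserves quasi-isomorphisms, and by the K\"unneth theorem the action of $\mathsf K$ gives a tensor functor out of the category it generates. In the category generated by $\mathsf P$ the operation $1\in\mathsf P(1,1)$ is an idempotent, which acts invertibly on $C^*(M)$, and its image generates a copy of $\cP$. Proposition \ref{prop:formal} thus gives the required functor.

Filter $C^*(M^J)$ by supports on the partial diagonals. The quotients are the complexes $C^*(\mathrm{Conf}_\pi(M))[-d(|J|-|\pi|)]$, for $\pi$ a partition of $J$. By the Yoneda lemma
\begin{equation}\label{eq:yoneda}
\Hom(F,F_D)\simeq F(D)^\vee
\end{equation}
for any presheaf $F$. Taking homotopy fixed points for $SO(d)^\pi$ shows that the cohomology of $\Hom(C^*(-^I),C^*(\mathrm{Conf}_\pi(-)))$ is free over $P^{\otimes\pi}$ on the set of functions $I\to\pi$. All these groups lie in even degrees. So the cohomology of $\Hom(C^*(-^I),C^*(-^J))$ has the same finite dimension in each degree as $\Hom_\cP(A^I,A^J)$.

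It remains to prove injectivity. Evaluate on $L\times\RR^d$ with its action of $SO(d)^L$, for a large finite set $L$. A basis element gives a matrix over $P^{\otimes L}$ with entries indexed by functions $f:I\sqcup J\to L$. The entry vanishes unless $f$ is constant on blocks. In that case it is the product over the blocks of the classes $ce^{j-1}$, each placed in the tensor factor given by $f$. Given a non-zero linear combination of basis elements, choose a finest partition occurring in it and an $f$ whose non-empty fibres are its blocks. The corresponding entry is non-zero.

By induction on $|J|$, the filtration shows that $C^*(\mathrm{Conf}_J(-))$ lies in the image. For $D=J\times\RR^d$ the presheaf $F_D$ is the Koszul complex on it for the generators of $P^{\otimes J}$, so lies in the image too. \qed

\medskip

For $k=\QQ$ or $\CC$ and a connected nilpotent space $X$ of finite type, write $X_k=\Map(C^*(X;k),k)$. Then $X_\QQ$ is the rationalisation of $X$, and $\pi_*(X_k)=\pi_*(X)\otimes k$. For $M$ simply-connected put
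\[\cE_k(N,M)=\operatorname*{holim}_{D\subset N}\Emb(D,M)_k,\qquad\cE_k(M)=\cE_k(M,M).\]

\begin{corollary}\label{cor:maps}
The space of tensor transformations $Z_M\to Z_N$ is $\cE_\CC(N,M)$.
\end{corollary}

\begin{proof}
We have $Z_N\simeq\operatorname{holim}_{D\subset N}Z_D$ as lax monoidal functors, because $N^I$ is the homotopy colimit of the $D^I$. So we may suppose that $N=D$. By \eqref{eq:yoneda} the functor $Z_D$ has the right adjoint $V\mapsto V\otimes F_D$, and the adjunction is one of lax monoidal functors. Passing to mates identifies transformations $Z_M\to Z_D$ with lax monoidal transformations $-\otimes Z_M(F_D)\to\mathrm{id}$. These are the algebra maps $C^*(\Emb(D,M))\to\CC$.
\end{proof}

\section{Closed virtual manifolds}\label{sec:closed}

Call a virtual manifold \emph{closed} if $\Delta$ exhibits $A$ as self-dual, up to a shift by $d$. Its \emph{trace} $\tau:A\to S[-d]$ is then dual to the unit, and we put $\kappa_c=\tau(c)$. We now describe closed virtual manifolds in terms of graphs.

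\subsection{Adjoining morphisms}

\begin{lemma}\label{lem:adjoin}
Let $f:X\to1$ be a morphism in a tensor category. There is a universal tensor category in which $f$ is given a nullhomotopy. It is generated by the old objects, and its complex of morphisms from $Y$ to $Y'$ has an exhaustive filtration with quotients $\Hom(Y,Y'\otimes\Sym^a(X[1]))$, for $a\geq0$. The same holds with all arrows reversed.
\end{lemma}

\begin{proof}
For a commutative algebra $B$ in the ind-completion, the category of compact $B$-modules is universal for an algebra map $B\to1$ \cite[Section 4.8.5]{HA}. Apply this to $B=1\otimes_{\Sym(X)}1$. For the last statement, pass to opposite categories.
\end{proof}

The case $f=0$ freely adjoins a morphism. Let $\cP^e\subset\cP$ be the subcategory in which all labels are powers of $e$. Let $\bar\cP^e$ be defined like $\cP^e$, but allowing blocks which do not meet $J$, including empty ones.

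\begin{lemma}\label{lem:trace}\mbox{}
\begin{enumerate}[(i)]
\item A virtual manifold is the same as a tensor functor on $\cP^e$ together with cocycles $p_1,\ldots,p_{n-1}$ of $A$.
\item Closed tensor functors on $\cP^e$ are the same as tensor functors on $\bar\cP^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:adjoin}, freely adjoining the $p_i$ allows each block any number of extra inputs labelled by them. This gives $\cP$, and proves (i).

For (ii), first adjoin a morphism $\tau:A\to1[-d]$ and put $t=(\tau\otimes1)\Delta$. Blocks may now have extra outputs closed off by $\tau$. So their labels lie in $\CC[e,t]$, and are divisible by $t$ if the block does not meet $J$. Next adjoin a nullhomotopy $h$ of $t-1:1\to A$. The spectral sequence of Lemma \ref{lem:adjoin} starts with partitions whose blocks are labelled by $\CC[e,t]\otimes\Lambda[h]$ or by $t\,\CC[e,t]\otimes\Lambda[h]$, with differential $h\mapsto t-1$. Both complexes have cohomology $\CC[e]$, so the evident functor from the resulting category to $\bar\cP^e$ is an equivalence. Finally, the space of pairs $(\tau,h)$ is the fibre over the unit of the map $\Map(A,1[-d])\to\Map(1,A)$ given by $\Delta$. It is contractible in the closed case.
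\end{proof}

\subsection{Graphs}
A \emph{framed point} of a virtual manifold is an $S$-algebra map $s:A\to S$ with nullhomotopies of $s(e)$ and of the $s(p_i)$; for a functor on $\cP^e$ we omit the latter. The space of framed points of $Z_M$ is $\Fr(M)_\CC$, where $\Fr(M)$ is the oriented frame bundle.

Suppose that $S$ has no cohomology in negative degrees, so that $\tau(1)$ has a unique nullhomotopy. Given a framed point of a closed virtual manifold, put $\nu=(s\otimes1)\Delta$. Then $\tau(\nu a)=s(a)$ and $\nu^2=\nu e=0$, and there is an orthogonal splitting $A\simeq(S\oplus S\nu)\oplus\bar A$.

Let $\mathsf O$ be the modular operad \cite{GK} with $\mathsf O(\gamma,r)=\CC$ whenever $2\gamma-2+r>0$. Let $\mathsf O_\infty\to\mathsf O$ be its minimal resolution. The generators $\mathsf W(\gamma,r)$ of $\mathsf O_\infty$ are the homology of the complex of stable graphs of genus $\gamma$ with $r$ legs, graded by the number of edges. They therefore lie in homological degrees $0\leq h\leq3\gamma-3+r$. The genus zero part of $\mathsf O_\infty$ is the cyclic operad $C_\infty$.

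Let $\bar H$ be a finite-dimensional graded vector space with a non-degenerate graded symmetric pairing of degree $-d$. Let $\cR(\bar H)$ be the quasi-free algebra corepresenting $\mathsf O_\infty$-algebra structures on $\bar H$. It is generated by the spaces $(\mathsf W(\gamma,r)\otimes\bar H^{\otimes r})_{\Sigma_r}$, and
\begin{equation}\label{eq:degree}
|w\otimes x_1\otimes\cdots\otimes x_r|=|x_1|+\cdots+|x_r|+d(\gamma-1)-h.
\end{equation}

\begin{proposition}\label{prop:graphs}
Suppose that $H^{<0}(S)=0$. Then $\Map(\cR(\bar H),S)$ is the space of closed tensor functors $\cP^e\to\Perf(S)$ with a framed point and an isometry $\bar A\simeq S\otimes\bar H$. The algebra $A$ is the unital $C_\infty$-algebra $S\oplus (S\otimes\bar H)\oplus S\nu$ defined by the genus zero part of the structure.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:trace}, the universal category for a closed functor with a framed point is that of compact modules over $A\otimes_{\CC[e]}\CC$ in $\bar\cP^e$. We also kill the free generator $\tau(1)$. In the resulting category, morphisms from $A^I$ to $A^J$ have a basis of labelled partitions of $I\sqcup J\sqcup\{\star\}$ in which the block of $\star$ has label $1$.

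The block of $\star$ is a tensor product of copies of $\nu$ and $s$. Passing to the summand $\bar A$ therefore discards exactly those partitions in which $\star$ is not alone, or in which another singleton has label $1$. The remaining blocks are pairs labelled by $1$, the empty block $\tau(e)=2+\dim\bar A$, and the forms $\tau(e^\gamma x_1\cdots x_r)$ with $2\gamma-2+r>0$. The copairing of $\bar A$ is $\Delta-\nu\otimes1-1\otimes\nu$, and $\nu$ annihilates $e$ and $\bar A$. So these forms compose as in $\mathsf O$.

Thus the universal category is $\Br(\mathsf O)$, whose morphisms are disjoint unions of strands, circles and corollas labelled by $\mathsf O$. It is equivalent to $\Br(\mathsf O_\infty)$. By Lemma \ref{lem:adjoin}, the latter is obtained from the Brauer category $\Br$ of strands and circles by successively attaching the generators $\mathsf W(\gamma,r)$. Extensions to it of the functor $\Br\to\Perf(S)$ given by $\bar H$ are therefore algebra maps $\cR(\bar H)\to S$.

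By the cobordism hypothesis in dimension one \cite{Lurie}, the category $\Br$ is obtained from the free tensor category on an object with a non-degenerate symmetric pairing by killing free endomorphisms of the unit. These come from the higher homology of $BO(2)$, so have negative degree. As $H^{<0}(S)=0$, a functor $\Br\to\Perf(S)$ is thus the same as an object with such a pairing. This proves the first statement.

For the second, the genus zero generators define a unital $C_\infty$-structure on $1\oplus\bar A\oplus1[-d]$ in $\Br(\mathsf O_\infty)$, and it maps to the strict multiplication of $A$ in $\Br(\mathsf O)$.
\end{proof}

The next result is the analogue in our setting of the real homotopy invariance of configuration spaces \cite{CW,Idrissi}. Its genus zero step is a theorem of Hamilton and Lazarev \cite{HL}.

\begin{proposition}\label{prop:unique}
Let $Z$ and $Z'$ be closed virtual manifolds over $\CC$ whose cohomology algebras are simply-connected. Suppose that there is an equivalence of algebras $Z(A)\simeq Z'(A)$ which preserves the traces and the cohomology classes $p_i$. Then there is an equivalence $Z\simeq Z'$ inducing the same map on cohomology.
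\end{proposition}

\begin{proof}
By Lemma \ref{lem:trace} (i) we may forget the $p_i$. Choosing framed points, we obtain two $\CC$-points of $\cR(\bar H)$, where $\bar H$ lies in degrees between $2$ and $d-2$. We must join them by a path. By \eqref{eq:degree}, a generator of genus $\gamma\geq1$ has degree at least $r+(d-3)(\gamma-1)\geq1$. So it suffices to join their restrictions to the subalgebra on the generators of genus zero.

Let $\LL$ be the free Lie algebra on the desuspended dual of $\bar H$, and let $\omega\in\LL$ be the quadratic element given by the pairing. The two restrictions are decomposable differentials $\delta,\delta'$ on $\LL$ which kill $\omega$. The Quillen models of the two algebras are obtained by adjoining a generator $\mu$ with boundary $\omega$. By hypothesis there is an isomorphism $\psi$ between these models whose linear part is the identity. For degree reasons it preserves $\LL$, and $\psi(\omega)=\omega+\delta'\beta$ with $\beta\in\LL$ of word length at least $m\geq2$.

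As the pairing is non-degenerate, there is a derivation $\theta$ raising word length by at least $m-2$ with $\theta(\omega)=\beta$. Composing $\psi$ with $\exp(-[\delta',\theta])$ increases $m$. After finitely many steps $\psi(\omega)=\omega$. Then $\log\psi$ is a derivation killing $\omega$ which gives a gauge equivalence from $\delta$ to $\delta'$, and hence the required path.
\end{proof}

\subsection{Deformations}
Let $M$ be closed and simply-connected, and let $S=\CC\oplus S^+$ be a test algebra or $C^*(S^1)$. Let $\Def_M(S)$ be the space of virtual manifolds $Z$ over $S$ with an equivalence $Z\otimes_S\CC\simeq Z_M$. They are closed by Nakayama's lemma. Let $\Def^\sigma_M(S)$ be the space of these together with nullhomotopies of the cocycles $\kappa_{\cL_i}\in S^+$, for $4i>d$. We define $\Def^\sigma_{M,D}$ similarly, deforming a framed point too.

For $j\geq2$ we write $\pi_j\Def_M=\pi_0\Def_M(C^*(S^j))$, and likewise for the variants. Perfect $C^*(X)$-modules are the same as unipotent local systems of perfect complexes on a connected space $X$. So by Corollary \ref{cor:maps} we have $\pi_j\Def_M=\pi_{j-1}\cE_\CC(M)$. For the same reason, an $M$-bundle over $X$ with trivial monodromy on cohomology gives a closed virtual manifold over $C^*(X)$, with the usual classes $\kappa_c$.

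\section{Comparison with diffeomorphisms}\label{sec:compare}

In this section we show that the obstruction to Theorem \ref{thm:main} depends only on a neighbourhood of the $2$-skeleton of $M$. We write $\cE$ for $\cE_\QQ$. Diffeomorphisms and homotopy automorphisms are taken relative to the boundary.

\subsection{Embedding calculus}
Let $M=N\cup U$ be a closed simply-connected manifold, cut along a hypersurface, where $N$ has a handle decomposition with indices at most $d-3$. Then $U$ is simply-connected. Let $\cE(U)$ be the homotopy limit of $\Emb_\partial(V,U)_\QQ$ over the open subsets $V\subset U$ which are disjoint unions of a collar of $\partial U$ and finitely many discs. Like $\cE(M)$, it is the endomorphism monoid of a presheaf \cite{BW}.

\begin{lemma}\label{lem:calculus}\mbox{}
\begin{enumerate}[(i)]
\item The component of the inclusion in $\Emb(N,M)$ is nilpotent of finite type, and its map to the corresponding component of $\cE(N,M)$ is a rationalisation.
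\item The fibre sequence $\Diff(U)\to\Diff(M)\to\Emb(N,M)$ maps to a fibre sequence $\cE(U)\to\cE(M)\to\cE(N,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from $M$ a handlebody and then $r$ further disjoint handles of indices $q_i$, where all indices are at most $d-3$. The complements form a strongly cocartesian cube of simply-connected spaces, whose edges are $(d-q_i-1)$-connected. By the Blakers--Massey theorem \cite{Goodwillie} its total fibre is $\sum(d-q_i-2)$-connected, and similarly for its faces. All iterated fibres are thus simply-connected, so the rationalised cube satisfies the same estimates.

(i) Both spaces are limits of Taylor towers \cite{Weiss99}, the first by the convergence theorem \cite{GW,GKlein}. By the estimate with all $q_i=0$, the $r$th layer of either tower is at least $(r-d+2)$-connected. By induction on handles, as in \cite[Section 5]{Weiss99}, the $r$th stages are obtained by the same finite sequence of homotopy pullbacks from the spaces $\Emb(D,M)$ and $\Emb(D,M)_\QQ$. Components of pullbacks of nilpotent spaces of finite type are again such, and rationalisation preserves them \cite{HMR}.

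(ii) The sets $N\cup V$ form a complete Weiss cover of $M$, so $\cE(M)$ is the homotopy limit of the $\cE(N\cup V,M)$ \cite{BW,KnK}. It suffices to show that the fibre of $\cE(N\cup V,M)\to\cE(N,M)$ is the rationalisation of $\Emb_\partial(V,U)$. By induction on the number of discs, enlarging $N$ at each step, we may assume that there is just one. The fibre is then the homotopy limit of $\Fr(M\setminus D)_\QQ$ over $D\subset N$. The estimates say that the functor $N'\mapsto(M\setminus N')_\QQ$ is analytic in handle indices at most $d-3$, so its Taylor tower converges at $N$ \cite[Section 2]{GW}. Hence the limit is $\Fr(M\setminus N)_\QQ$, as required.
\end{proof}

\subsection{Surgery}
Let $X$ be $M$ or $U$. Let $\bDiff(X)$ be its group of block diffeomorphisms, and let $\Aut^s(X)$ be its monoid of homotopy automorphisms over $BSO$. Let $\cE^s_k(X)$ be the space of maps $X\to X_k$ over $BSO_k$, relative to the boundary. The map $\Aut^s(X)\to\cE^s(X)$ is a rationalisation on components and is finite-to-one on $\pi_0$ \cite{HMR}. Taking derivatives gives a square
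\begin{equation}\label{eq:square}
\begin{array}{ccc}
\Diff_0(X)&\longrightarrow&\cE(X)\\
\downarrow&&\downarrow\\
\bDiff_0(X)&\longrightarrow&\cE^s(X),
\end{array}
\end{equation}
and the square for $U$ maps to the square for $M$. We use two consequences of simply-connected surgery theory \cite{Wall}; compare \cite{BM,Sullivan}.
\begin{enumerate}[(S1)]
\item There are maps $\pi_j(\cE^s(X),\bDiff_0(X))\otimes\QQ\to L_{j+d+1}(\ZZ)\otimes\QQ$, natural for $U\subset M$, which are bijective for $j\geq2$ and injective for $j=1$.
\item Only finitely many elements of $\pi_0\Diff(X)$ become trivial in $\pi_0\cE^s(X)$.
\end{enumerate}
Both follow from the surgery exact sequence and the finiteness of the homotopy groups of $G$. For (S2) one also uses that $\pi_0\Diff(X)=\pi_0\bDiff(X)$ \cite{Cerf}, and that $L_{d+2}(\ZZ)$ acts through the finite group $bP_{d+2}$.

Put $\Err_j(X)=\pi_j(\cE(X),\Diff_0(X))\otimes\QQ$ for $j\geq1$; for $j=1$ this is the rationalised cokernel of the map on fundamental groups. By (S1) there are maps
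\[\varsigma_j:\Err_j(X)\longrightarrow L_{j+d+1}(\ZZ)\otimes\QQ.\]
Say that $X$ is \emph{good} if $\varsigma_j$ is bijective for $j\geq2$ and injective for $j=1$.

\begin{proposition}\label{prop:locality}
The map $\Err_j(U)\to\Err_j(M)$ is an isomorphism for all $j\geq1$, and commutes with $\varsigma_j$.
\end{proposition}

\begin{proof}
For $j\geq2$ this follows from Lemma \ref{lem:calculus}, as the relative homotopy groups of $\Emb(N,M)\to\cE(N,M)$ are torsion in these degrees. Let $j=1$; we freely replace elements by multiples.

An element $a\in\pi_1\cE(M)$ restricts to the image of some $b\in\pi_1\Emb(N,M)$. The boundary of $b$ in $\pi_0\Diff(U)$ is trivial in $\pi_0\cE(U)$, so has finite order by (S2). Hence $b$ lifts to $\pi_1\Diff(M)$, and the difference between $a$ and this lift comes from $\pi_1\cE(U)$. This proves surjectivity.

Suppose that $a\in\pi_1\cE(U)$ has the same image as $f\in\pi_1\Diff(M)$. Then the restriction of $f$ to $N$ has finite order, so $f$ comes from $\pi_1\Diff(U)$. The difference $a-f$ comes from $\pi_2\cE(N,M)=\pi_2\Emb(N,M)\otimes\QQ$, so again from $\pi_1\Diff(U)$. This proves injectivity.
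\end{proof}

\subsection{The comparison map}
By the family signature theorem for block bundles \cite{RWsig}, the classes $\kappa_{\cL_i}$ with $4i>d$ vanish on the classifying space of block diffeomorphisms of $M$ acting trivially on rational cohomology. Fix nullhomotopies there. Restricting them to $B\Diff_0(M)$ defines the map of Theorem \ref{thm:main}. The homotopy groups of $B\Diff_0(M)$ are finitely generated \cite{BKK}, so taking $S=C^*(S^j)$ gives maps
\[\phi_j:\pi_j(B\Diff_0(M))\otimes\CC\longrightarrow\pi_j\Def_M^\sigma,\qquad j\geq2.\]

\begin{lemma}\label{lem:good}
If $M$ is good, then all the $\phi_j$ are isomorphisms. If $\phi_j$ is an isomorphism for $j\leq m+2$, then the condition on $\varsigma_j$ holds for $j\leq m$.
\end{lemma}

\begin{proof}
The class $\kappa_{\cL_i}$ is defined on $B\Aut^s_0(M)$. It is non-zero on $\pi_{4i-d}$, as one sees by altering the stable tangent bundle of $S^{4i-d}\times M$ on the top cell. It vanishes on $B\bDiff_0(M)$. Comparing with (S1), we see that $B\bDiff_0(M)$ has the same rational homotopy groups in degrees $j\geq2$ as the fibre of
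\[(\kappa_{\cL_i})_i:B\Aut_0^s(M)\longrightarrow\prod_{4i>d}K(\QQ,4i-d),\]
whichever nullhomotopies were chosen.

The map $\cE_\CC(M)\to\cE^s_\CC(M)$ records the effect of a transformation on the algebra $A$ and its Pontrjagin cocycles, where $p_n=e^2$ and $p_i=0$ for $i>n$. The trace of a deformation is the projection onto the top cohomology of the fibre, so the $\kappa_{\cL_i}$ depend only on these data. It follows that $\pi_j\Def^\sigma_M=\pi_{j-1}\mathcal Z_\CC$, where
\[\mathcal Z_k=\cE_k(M)\times^h_{\cE^s_k(M)}\bDiff_0(M)_k.\]
By the five lemma applied to \eqref{eq:square}, $M$ is good if and only if $\pi_j\Diff_0(M)\otimes\QQ\to\pi_j\mathcal Z_\QQ$ is an isomorphism for all $j\geq1$, and similarly in a range.

Finally, $\mathcal Z_k$ is the space of $k$-points of a rational algebra, namely a colimit of cochain algebras. So $\pi_j\mathcal Z_k=\Hom_\QQ(T_j,k)$, where $T_j$ is a cohomology group of the cotangent complex at the base point. Either hypothesis makes $T_j$ finite-dimensional, and then the statements over $\QQ$ and over $\CC$ are equivalent.
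\end{proof}

There are analogous maps $\pi_j(B\Diff(M,D^d))\otimes\CC\to\pi_j\Def^\sigma_{M,D}$ for diffeomorphisms fixing a disc. The forgetful maps have fibres $\Fr(M)$ and $\Fr(M)_\CC$, so these are isomorphisms in a range of degrees whenever the $\phi_j$ are, and conversely.

\section{Manifolds of large genus}\label{sec:genus}

We now verify goodness, in a range growing with the genus, for one spin and one non-spin family of manifolds.

\subsection{The spin case}
Let $\bar H=H^n(W_g;\CC)$, placed in degree $n$. Let $\cR$ be the tensor product of $\cR(\bar H)$ with the free algebra on the coefficients of positive degree of cocycles $p_i\in\bar A\oplus S\nu$, for $i<n$. This algebra carries a universal virtual manifold. Let $\cR^\sigma$ be obtained from it by adjoining generators $y_i$ with $dy_i=\kappa_{\cL_i}$, for $4i>d$.

Let $M$ be closed and simply-connected with the same rational cohomology and Pontrjagin classes as $W_g$. Over a test algebra, an isometry $\bar A\simeq S\otimes\bar H$ lifting the given one exists and is unique, because $\bar H$ lies in a single degree. So Lemma \ref{lem:trace} and Proposition \ref{prop:graphs} give
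\begin{equation}\label{eq:rep}
\pi_j\Def^\sigma_{M,D}=\pi_j\Map(\cR^\sigma,\CC)\quad\text{for }j\geq2.
\end{equation}
Let $\Tor(M,D^d)\subset\Diff(M,D^d)$ be the subgroup acting trivially on rational cohomology. Its universal bundle gives in the same way a map $\cR^\sigma\to C^*(B\Tor(M,D^d))$, which induces the comparison maps on homotopy groups.

We use the following results of Kupers and Randal-Williams \cite[Theorem A]{KRWtor}, \cite[Theorems A and C]{KRWalg}. The space $B\Tor(W_g,D^d)$ is nilpotent. In a range of degrees tending to infinity with $g$, its cohomology is generated by the classes
\[\kappa_c(v_1,\ldots,v_r)=\tau(c\,v_1\cdots v_r)\]
of positive degree, where $v_i\in\bar H$ and $c$ is a monomial in $e$ and the $p_i$ with $n<4i<4n$. A complete set of relations consists of multilinearity, graded symmetry, the equations $\kappa_{\cL_i}=0$, and the contraction formulas
\[\sum_l\kappa_c(\ldots,a_l)\,\kappa_{c'}(a_l^\#,\ldots)=\kappa_{cc'}(\ldots),\qquad\sum_l\kappa_c(\ldots,a_l,a_l^\#)=\kappa_{ec}(\ldots),\]
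where $a_l$ and $a_l^\#$ are dual bases.

\begin{proposition}\label{prop:stable}
Let $\cR^\sigma\to C^*(B\Tor(W_g,D^d))$ be a map which sends the classes $\tau(c\,v_1\cdots v_r)$ to the classes above. Then it is an isomorphism on cohomology in a range of degrees tending to infinity with $g$.
\end{proposition}

\begin{proof}
By \eqref{eq:degree} and $n\geq3$, each generator of $\cR$ has positive degree, and its degree is at least the number of factors $\bar H$ it contains. Let $\mathbf G$ be the isometry group of $\bar H$. In degrees at most $m$ the complex $\cR^\sigma$ therefore only contains representations of $\mathbf G$ which occur in $\bar H^{\otimes J}$ with $|J|\leq m$.

For large $g$, the fundamental theorems of invariant theory identify $(\cR\otimes\bar H^{\otimes J})^{\mathbf G}$, in such degrees, with a complex of graphs. These have vertices labelled by generators of $\mathsf O_\infty$, legs labelled by $J$, and further legs labelled by the $p_i$; there are also the free generators $\kappa_{p_i}$. As $\mathsf O_\infty\to\mathsf O$ is a quasi-isomorphism, the cohomology is concentrated in homological degree $h=0$. It has a basis of partitions of $J$ with blocks labelled by monomials $c$, and is a free module over the polynomial ring on the empty blocks $\kappa_c$ with $|c|>d$.

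The $\kappa_{\cL_i}$ are linear forms in these polynomial generators. They lie in distinct degrees, and they are non-zero because every coefficient of $\cL_i$ is non-zero \cite{BB}. So they form a regular sequence. Hence, in a range, $H^*(\cR^\sigma)$ is the quotient by the $\kappa_{\cL_i}$ of the universal ring of strict Frobenius algebras with framed point and Pontrjagin elements. This ring is generated by the $\tau(c\,v_1\cdots v_r)$, and these satisfy the listed relations. The presentation therefore supplies an inverse map.
\end{proof}

As $B\Tor(W_g,D^d)$ is nilpotent of finite type, Proposition \ref{prop:stable} and \eqref{eq:rep} show that $\phi_j$ is an isomorphism for $W_g$ when $g$ is large compared with $j$.

\subsection{The non-spin case}
Take the non-trivial $D^{d-1}$-bundle over $S^2$, and attach a $3$-handle along twice the generator of $\pi_2$. The boundary $\Sigma$ of the result is a simply-connected rational homology $d$-sphere, which has $\pi_2(\Sigma)=\ZZ/2$ and is not spin. Put $M_g=\Sigma\#W_g$.

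We shall use Wall's theorem \cite{WallGC} in the following form. Let $M$ be closed and simply-connected with $d\geq6$, and let $U\subset M$ be a regular neighbourhood of a wedge of $2$-spheres which generate $\pi_2(M)$. Then $M$ is obtained from $U$ by attaching handles of index at least $3$. Thus Proposition \ref{prop:locality} applies to $U\subset M$.

\begin{proposition}\label{prop:nonspin}
The map $\phi_j$ is an isomorphism for $M_g$ when $g$ is large compared with $j$.
\end{proposition}

\begin{proof}
Connected sum with $\Sigma$ gives a map from $Y_0=B\Diff(W_g,D^d)$ to $Y_1=B\Diff(M_g,D^d)$. Proposition \ref{prop:stable} applies to the composite
\[\cR^\sigma\longrightarrow C^*(B\Tor(M_g,D^d))\longrightarrow C^*(B\Tor(W_g,D^d)).\]
So in a range $\pi_j(Y_1)\otimes\QQ=(\pi_j(Y_0)\otimes\QQ)\oplus K_j$, where $K_j$ is the kernel of the comparison map for $(M_g,D^d)$. We must show that $K_j=0$, and we begin with three observations.

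First, $\pi_1(Y_0)\to\pi_1(Y_1)$ has finite kernel and image of finite index. Indeed, by Sullivan's theorem \cite[Theorem 13.3]{Sullivan} both groups map with finite kernel onto arithmetic subgroups of the group of rational tangential self-equivalences, and this group is the same for the two manifolds.

Secondly, $\pi_1(Y_1)$ acts trivially on $K_j$. Let $U$ be a tubular neighbourhood of a sphere generating $\pi_2(M_g)=\ZZ/2$, disjoint from $D^d$. The elements of $K_j$ come from $\Err_j(M_g)$, so by Proposition \ref{prop:locality} they are represented by families of diffeomorphisms supported in $U$. Homotopic $2$-spheres in $M_g$ are isotopic, and $\pi_2SO(d-2)=0$. So every mapping class has a representative supported away from $U$, which commutes with these families.

Thirdly, the Hurewicz map $K_j\to H_j(Y_1;\QQ)$ vanishes in a range. Let $\theta:B\to BSO(d)$ be the $n$th Moore--Postnikov stage of the tangent bundle of $M_g$. The space $B$ is rationally the $n$-connected cover of $BSO(d)$. By Galatius and Randal-Williams \cite[Corollary 1.8]{GRW}, the moduli space of $\theta$-manifolds covering $Y_1$ has the homology of a component of $\Omega^\infty MT\theta$ in a range. In that range its rational cohomology is therefore generated by the $\kappa_c$. The space of $\theta$-structures on $M_g$ relative to $D^d$ has torsion higher homotopy groups, as $M_g$ is rationally $(n-1)$-connected and the fibre of $\theta$ is $(n-1)$-truncated. So $K_j$ lifts to this moduli space. The $\kappa_c$ vanish on $K_j$ because they are defined on $\Def_{M_g}$, which proves the claim.

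Let $j\geq2$ be least with $K_j\neq0$, and let $Y_1'\to Y_1$ be the finite cover given by the image of $\pi_1(Y_0)$. By the relative Hurewicz theorem for universal covers and the first two observations, $H_j(Y_1',Y_0;\QQ)=K_j$. So $K_j$ injects into $H_j(Y_1';\QQ)$. On the other hand, by the second observation the transfer sends the Hurewicz image of $a\in K_j$ in $Y_1$ to a non-zero multiple of its Hurewicz image in $Y_1'$. The third observation now gives $a=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Choose a regular neighbourhood $U\subset M$ of a wedge of $2$-spheres generating $\pi_2(M)$. If $M$ is spin then $U$ embeds in $W_g$. If not, then $U$ embeds in $M_g$ so as to generate $\pi_2$. By Lemma \ref{lem:good} and Proposition \ref{prop:locality}, the condition on $\varsigma_j$ holds for $U$ in a range tending to infinity with $g$. But $g$ is arbitrary, so $U$ is good. Hence $M$ is good, and all the $\phi_j$ are isomorphisms.

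We show by induction on $\dim S$ that every fibre of the map in the theorem is contractible. This is clear for $S=\CC$. Otherwise let $x\in S$ be a non-zero element of maximal degree $j\geq2$, and put $S'=S/(x)$. This square-zero extension is a homotopy pullback
\[S\simeq S'\times^h_{C^*(S^{j-1})}\CC.\]
The source of our map sends this to a pullback. The space $\Def^\sigma_M(S)$ is a union of components of the corresponding pullback, because $\Perf(S)$ embeds fully faithfully in the pullback of the categories of perfect modules. Thus each fibre for $S$ is a pullback of a fibre for $S'$ and a point, over the fibre at the base point for $C^*(S^{j-1})$. The first is contractible by induction. The last is contractible because $B\Diff_0(M)$ is simply-connected and the $\phi_i$ are isomorphisms for $i\geq2$.

For the final statement, note that the quotient of the complex minimal model of $B\Diff_0(M)$ by its elements of degree greater than $m$ is a test algebra, and that the quotient map is injective on cohomology in degrees at most $m$. \qed

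\section{Relations in tautological rings}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
(i) Let $S$ be the quotient of $\cU(M)\otimes\CC$ by its elements of degree greater than $m$, with zero differential. It is a test algebra, and the universal family gives a closed virtual manifold over it in which the $\kappa_{\cL_i}$ are zero for $4i>d$. Its reduction is the strict virtual manifold $H\otimes\CC$. Since $M$ is formal, Proposition \ref{prop:unique} gives an equivalence between this and $Z_M$ which induces the identity on cohomology. We obtain a point of $\Def^\sigma_M(S)$, and hence by Theorem \ref{thm:main} a ring homomorphism
\begin{equation}\label{eq:realise}
H^*(B\Diff_0(M);\CC)\longrightarrow S
\end{equation}
sending $\kappa_c$ to $\kappa_c$. As $m$ is arbitrary, every relation in $R_0^*(M)$ holds in $\cU(M)$.

(ii) Let $E\to B=B\Diff_0(M)$ be the universal bundle. The first non-zero differential in its Serre spectral sequence would give a non-zero derivation of $H$ of negative degree. So $H^*(E;\QQ)$ is a free module over $H^*(B;\QQ)$, and with its Pontrjagin classes it is a family. The element $\Delta$ is the class of the fibrewise diagonal, so $e$ is the Euler class of the vertical tangent bundle. The family signature theorem gives \eqref{eq:sig}. There is therefore a homomorphism $\cU(M)\to H^*(B;\QQ)$ sending $\kappa_c$ to $\kappa_c$, which proves injectivity.

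(iii) Let $B$ be the finite cover of $B\Diff^+(M)$ on which the monodromy on $H$ is trivial. By transfer, $R^*(M)$ embeds in its cohomology. The argument of (ii) applies to the even-degree part of $H^*(B;\QQ)$, and shows that every relation among the $\kappa_c$ in $\cU(M)$ holds in $R^*(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:invariance}]
If $M$ and $M'$ have the same invariants, then $Z_M\simeq Z_{M'}$ by Proposition \ref{prop:unique}. So $\Def^\sigma_M\simeq\Def_{M'}^\sigma$, compatibly with the $\kappa_c$, and Theorem \ref{thm:main} shows that the same relations hold in $R_0^*(M)$ and $R_0^*(M')$. These rings determine $R^*(M)/\sqrt0$ and $R^*(M')/\sqrt0$. Evaluating the equivalence on the truncations of one minimal model and passing to the limit gives a map between the two minimal models. It induces an isomorphism on homotopy groups, so is an isomorphism.
\end{proof}

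\section{Addenda}

\subsection{Complex projective spaces}

\begin{proof}[Proof of Corollary \ref{cor:CP}]
The manifold $\CC P^n$ satisfies all the hypotheses of Theorem \ref{thm:explicit}. In any family, the generator of $H^2$ has a unique lift $x$ whose monic relation $f$ has no term in $x^n$. Then $A=R[x]/(f)$, and the $p_i$ have the stated form for unique $b_{ij}$. For degree reasons the trace is the coefficient of $x^n$. The inverse form is $(f(x)-f(y))/(x-y)$, so $e=f'(x)$. Thus every family satisfying \eqref{eq:sig} is isomorphic to one induced from the family in the statement, and the same relations hold there as in $\cU(\CC P^n)$.
\end{proof}

The uniqueness of this normal form gives more. The $a_j$ and $b_{ij}$ are characteristic classes of $\CC P^n$-bundles over simply-connected bases, and the homomorphisms \eqref{eq:realise} for this family send them to themselves. So the whole ring $\QQ[a_j,b_{ij}]/(\kappa_{\cL_i})$ embeds in $H^*(B\Diff_0(\CC P^n);\QQ)$. The necessary conditions for smoothing a tangential fibration considered in \cite{Berglund}, concerning the Euler class and the signature, therefore generate all relations among these classes.

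\subsection{Products of odd spheres}

\begin{proof}[Proof of Theorem \ref{thm:notfg}]
Let $r=\lceil(n+2)/4\rceil$. As $n\geq9$ is odd, we have $r\geq2$, $4r-n\geq3$ and $2r+1\leq n-1$. Put
\[R=\QQ[z]\otimes\Lambda[\alpha,\beta],\qquad|z|=4,\quad|\alpha|=|\beta|=4r-n,\]
and let $A=R\otimes H^*(S^n\times S^n;\QQ)$ with the product algebra structure. Its element $e$ is zero, since the Euler characteristic is. Let $a,b$ be the standard basis of $H^n$, and put $v=\alpha a+\beta b\in A^{4r}$. Then $\tau(v)=0$, $\tau(v^2)=\pm2\alpha\beta$ and $v^3=0$.

The coefficient of $p_{2r}$ in $\cL_{2r}$ is non-zero. So there is a $\lambda\in\QQ$ such that the total Hirzebruch class of $q=1+v+\lambda v^2$ has no term in $v^2$, and then $\tau(\cL(q))=0$. Define a family by the total Pontrjagin class
\[p=(1+z)\,q.\]
This is allowed, because $p_i=0$ for $i>2r+1$, and in particular for $i\geq n$. By multiplicativity $\tau(\cL(p))=\cL(1+z)\,\tau(\cL(q))=0$, so \eqref{eq:sig} holds. We have $p_1=z$ and $p_r=v$, and hence
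\[\kappa_{p_1^mp_r^2}=\pm2z^m\alpha\beta\neq0\quad\text{for all }m\geq0.\]

The manifold $S^n\times S^n$ is formal, so by Theorem \ref{thm:explicit} (i) these classes are non-zero in $R^*(S^n\times S^n)$. Thus this ring is infinite-dimensional. All its elements of positive degree are nilpotent \cite[Theorem 1.1 (ii)]{GGRW}, so it cannot be finitely generated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baraglia} D. Baraglia, \emph{Tautological classes of definite 4-manifolds}, Geom. Topol. 27 (2023).

\bibitem{Berglund} A. Berglund, \emph{Characteristic classes for families of bundles}, Selecta Math. 28 (2022).

\bibitem{BB} A. Berglund and J. Bergstr\"om, \emph{Hirzebruch $L$-polynomials and multiple zeta values}, Math. Ann. 372 (2018).

\bibitem{BM} A. Berglund and I. Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. 224 (2020).

\bibitem{BCH} P. Boavida de Brito, J. Cirici and G. Horel, \emph{Equivariant formality of the little disks operad}, arXiv:2501.03726.

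\bibitem{BW} P. Boavida de Brito and M. Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. 15 (2013).

\bibitem{BKK} M. Bustamante, M. Krannich and A. Kupers, \emph{Finiteness properties of automorphism spaces of manifolds with finite fundamental group}, Math. Ann. 388 (2024).

\bibitem{CW} R. Campos and T. Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023).

\bibitem{Cerf} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem{FNW} M. Felder, F. Naef and T. Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. 29 (2023).

\bibitem{GGRW} S. Galatius, I. Grigoriev and O. Randal-Williams, \emph{Tautological rings for high-dimensional manifolds}, Compos. Math. 153 (2017); numbering as in arXiv:1511.06445.

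\bibitem{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).

\bibitem{GK} E. Getzler and M. Kapranov, \emph{Modular operads}, Compositio Math. 110 (1998).

\bibitem{Goodwillie} T. Goodwillie, \emph{Calculus II: analytic functors}, $K$-Theory 5 (1992).

\bibitem{GKlein} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory: Part II}, Geom. Topol. 3 (1999).

\bibitem{Grigoriev} I. Grigoriev, \emph{Relations among characteristic classes of manifold bundles}, Geom. Topol. 21 (2017).

\bibitem{HL} A. Hamilton and A. Lazarev, \emph{Symplectic $C_\infty$-algebras}, Mosc. Math. J. 8 (2008).

\bibitem{HMR} P. Hilton, G. Mislin and J. Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.

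\bibitem{Hinich} V. Hinich, \emph{Rectification of algebras and modules}, Doc. Math. 20 (2015).

\bibitem{Idrissi} N. Idrissi, \emph{The Lambrechts--Stanley model of configuration spaces}, Invent. Math. 216 (2019).

\bibitem{JF} T. Johnson-Freyd, \emph{Poisson AKSZ theories and their quantizations}, in String-Math 2013, Proc. Sympos. Pure Math. 88, 2014.

\bibitem{KW} A. Khoroshkin and T. Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem{KnK} B. Knudsen and A. Kupers, \emph{Embedding calculus and smooth structures}, Geom. Topol. 28 (2024).

\bibitem{Kon} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol. II, Birkh\"auser, 1994.

\bibitem{KKdisc} M. Krannich and A. Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).

\bibitem{KKPW} M. Krannich and A. Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.

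\bibitem{KRWtor} A. Kupers and O. Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).

\bibitem{KRWalg} A. Kupers and O. Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma 8 (2020).

\bibitem{KRWdisc} A. Kupers and O. Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. 38 (2025).

\bibitem{LS} P. Lambrechts and D. Stanley, \emph{Poincar\'e duality and commutative differential graded algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem{Lurie} J. Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008; see also Y. Harpaz, \emph{The cobordism hypothesis in dimension 1}, arXiv:1210.0229.

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).

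\bibitem{Meier} W. Meier, \emph{Some topological properties of K\"ahler manifolds and homogeneous spaces}, Math. Z. 183 (1983).

\bibitem{Petersen} D. Petersen, \emph{Minimal models, GT-action and formality of the little disk operad}, Selecta Math. 20 (2014).

\bibitem{Prigge} N. Prigge, \emph{Tautological rings of fibrations}, arXiv:1905.02676.

\bibitem{Prigge2} N. Prigge, \emph{Tautological rings of fake quaternionic spaces}, arXiv:2304.13825.

\bibitem{RW18} O. Randal-Williams, \emph{Some phenomena in tautological rings of manifolds}, Selecta Math. 24 (2018).

\bibitem{RWsig} O. Randal-Williams, \emph{The family signature theorem}, arXiv:2204.11696.

\bibitem{ST} H. Shiga and M. Tezuka, \emph{Rational fibrations, homogeneous spaces with positive Euler characteristics and Jacobians}, Ann. Inst. Fourier 37 (1987).

\bibitem{Sullivan} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

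\bibitem{WallGC} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).

\bibitem{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem{Weiss99} M. Weiss, \emph{Embeddings from the point of view of immersion theory: Part I}, Geom. Topol. 3 (1999).

\bibitem{Weiss21} M. Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. 25 (2021).

\bibitem{Willwacher} T. Willwacher, \emph{Configuration spaces of points and real Goodwillie--Weiss calculus}, arXiv:2302.07369.

\end{thebibliography}

\end{document}
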